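\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\def\Re{\operatorname{Re}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\de{\delta}
\def\hd{\widehat\delta}
\def\al{\alpha}
\def\ov{\overline}

\title[Proper maps without pseudoconvexity]
{Boundary distance and Condition R for proper maps of
non-pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a proper holomorphic map between arbitrary bounded Lipschitz
domains in $\C^n$ distorts the distance to the boundary by at most a power.
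As a consequence, the theorems of Bell, Bell--Catlin and
Diederich--Forn\ae ss on smooth extension under Condition R hold with no
pseudoconvexity assumption.
\end{abstract}

\maketitle

\section{Behavior of proper holomorphic maps near the boundary}
\label{behav}

Let $D\Subset\C^n$ be a domain. We write $\de_D(z)$ for the distance from
$z\in D$ to $\partial D$, and $\hd_D(z)$ for the radius of the largest
univalent ball centered at $z$ in the envelope of holomorphy of $D$. Then
$\de_D\le\hd_D$, and the two functions coincide exactly when $D$ is
pseudoconvex. The properties of $\hd_D$ that we use are collected in Section
\ref{propdist}, Proposition \ref{list}.

We call $D$ {\it Lipschitz} if it is locally, in suitable real orthogonal
coordinates, the region above the graph of a Lipschitz function, and
{\it smooth} if its boundary is $\mathcal C^\infty$-smooth. A smooth domain
satisfies {\it Condition R} if its Bergman projection $P_D$ maps
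$\mathcal C^\infty(\ov D)$ into itself.

Let $f:D\to G$ be a proper holomorphic map between bounded domains in $\C^n$.
The usual first step in the study of $f$ at the boundary is the estimate
\begin{equation}
\label{dist}
\de_D(z)^{1/\beta}\lesssim\de_G(f(z))\lesssim\de_D(z)^{\beta},\quad z\in D,
\end{equation}
for some $\beta>0$. For pseudoconvex domains with $\mathcal C^2$-smooth
boundary it is due to Range \cite{Ran} and Diederich--Forn\ae ss \cite{DF79}.
It comes from the Hopf lemma and the bounded plurisubharmonic exhaustion
functions of \cite{DF77}; by Harrington \cite{Har}, these functions also exist
on pseudoconvex Lipschitz domains. On a non-pseudoconvex domain there is no
such function, and \eqref{dist} has been known only under extra hypotheses.
Lempert \cite{Lem} obtained the upper bound for biholomorphic maps of smooth
domains such that $P_D(\mathcal C_0^\infty(D))\subset L^{2+\eps}(D)$ and
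$P_G(\mathcal C_0^\infty(G))$ contains a function bounded away from $0$; see
the account in \cite[Section 3]{Fu}. The first of these conditions fails on
Barrett's domain \cite{Bar84}.

Our first result removes all such hypotheses.

\begin{proposition}\label{main}
If $D,G\Subset\C^n$ are Lipschitz domains, then every proper holomorphic map
$f:D\to G$ satisfies \eqref{dist}. The exponent $\beta$ depends only on $D$,
$G$ and the multiplicity of $f$.
\end{proposition}

After Fefferman's theorem \cite{Fef}, Bell and Ligocka \cite{BL} proved that a
biholomorphic map between smooth domains extends smoothly if {\it both} domains
satisfy Condition R. Bell \cite{Bell81} then showed that Condition R on
{\it one} of them is enough, provided that they are pseudoconvex. This was
extended to proper maps of pseudoconvex domains, with Condition R on the
source, by Bell--Catlin \cite{BC} and Diederich--Forn\ae ss \cite{DF82}. For
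non-pseudoconvex domains, Bell's extension theorem \cite{Bell84} again needs
Condition R on both sides. As far as we know, it has remained open whether the
one-sided theorems hold without pseudoconvexity. We show that they do.

\begin{proposition}\label{proper}
Let $D,G\Subset\C^n$ be smooth domains. If $D$ satisfies Condition R, then
every proper holomorphic map $f:D\to G$ extends $\mathcal C^\infty$-smoothly
to $\ov D$.
\end{proposition}

\begin{proposition}\label{biho}
Let $D,G\Subset\C^n$ be smooth domains, one of which satisfies Condition R.
Then every biholomorphic map $f:D\to G$ extends to a
$\mathcal C^\infty$-diffeomorphism of $\ov D$ onto $\ov G$. In particular,
Condition R is a biholomorphic invariant of smooth bounded domains.
\end{proposition}

These results apply, for instance, when $D$ is any smooth Reinhardt domain
\cite{Str}, any smooth domain with transverse symmetries \cite{Bar82}, or any
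smooth complete Hartogs domain in $\C^2$ \cite{BS}. Nothing is assumed about
$G$ beyond smoothness. We do not settle the mapping problem for two smooth
domains both of which fail Condition R.

The idea behind Proposition \ref{main} resembles one of Dieu, Nikolov and Thomas
\cite{DNT}. To estimate invariant metrics near a point where the Levi form has
a negative eigenvalue, they replace the Kobayashi indicatrix by its envelope
of holomorphy, and then use the Hartogs phenomenon. We likewise replace the
ball $B(z,\de_D(z))$ by the largest ball about $z$ in the envelope of
holomorphy. This gives a negative plurisubharmonic function comparable to a
power of $\hd_D$ (Proposition \ref{psh}). Such a function says little where
$\hd_D$ is large. But at those points the Hartogs phenomenon bounds the
derivative of $f$, and the two pieces of information together give
\eqref{dist}. Envelopes of holomorphy were used in the mapping problem by
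Diederich and Pinchuk \cite{DP}, for real-analytic domains in $\C^2$.
\smallskip

\noindent{\bf Remark.} (a) In Proposition \ref{main}, Lipschitz cannot be
weakened to H\"older, even for $n=1$. Let
$D=\{x+iy:0<x<1,\ |y|<x^p\}$ with $p>1$, and let $f$ be a conformal map of $D$
onto the unit disc $\D$. By Koebe's theorem the hyperbolic distance in $D$
from $1/2$ to a small $x>0$ is $\gtrsim x^{1-p}$. So
$1-|f(x)|\lesssim\exp(-cx^{1-p})$, whereas $\de_D(x)\asymp x^p$.

(b) In spite of Barrett's example, the Jacobian $J=\det f'$ of a proper map
between Lipschitz domains always lies in $L^{2+\eps}(D)$ for some $\eps>0$.
Indeed, $|J|\lesssim\de_D^{-n}$, so for $0<n\eps<\beta$
$$
\int_D|J|^{2+\eps}\lesssim\int_D|J|^2\de_D^{-n\eps}
\lesssim\int_G\de_G^{-n\eps/\beta}<\infty.
$$

\section{Proof of Proposition \ref{main}}
\label{proof1}

After affine changes of variables, we assume from now on that all domains
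contain $0$ and have diameter at most $1$.

If $D$ is Lipschitz, then there are open sets $U_1,\dots,U_L$ covering
$\partial D$, unit vectors $\nu_1,\dots,\nu_L$ and constants
$c_0,s_0\in(0,1)$ such that
\begin{equation}
\label{lip}
z+s\nu_j\in D,\qquad \de_D(z+s\nu_j)\ge c_0(\de_D(z)+s)
\end{equation}
for $z\in D\cap U_j$ and $0\le s\le s_0$. This holds because, in each chart,
$\de_D$ is comparable to the height above the graph.

The proof rests on the following version of the
Diederich--Forn\ae ss--Harrington theorem for arbitrary domains.

\begin{proposition}
\label{psh}
On any Lipschitz domain $D\Subset\C^n$ there is a continuous
plurisubharmonic function $u$ such that
$$
-u\asymp\hd_D^{\,\al}\quad\mbox{on }D
$$
for some $\al=\al_D\in(0,1]$.
\end{proposition}

No regularity of the envelope of holomorphy is needed for this. We combine it
with a well-known weak form of the Hopf lemma.

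\begin{lemma}
\label{hopf}
For any Lipschitz domain $D\Subset\C^n$ there is $\gamma=\gamma_D\ge1$ such
that each negative plurisubharmonic function $u$ on $D$ satisfies
$-u\ge c\,\de_D^{\gamma}$, with $c=c(u)>0$.
\end{lemma}

\noindent{\it Proof of Proposition \ref{main}.}
The map $f$ is a branched covering of $G$ of some finite multiplicity $m$ (see
\cite[Chapter 15]{Rud}). Let $z^1(w),\dots,z^m(w)$ be the preimages of
$w\in G$, repeated according to multiplicity. As an unordered $m$-tuple they
depend continuously on $w$. Outside a proper analytic subset of $G$ they are
locally holomorphic in $w$. In what follows $z\in D$ and $w=f(z)$, and the
constants do not depend on $z$.
\smallskip

{\it The upper estimate.} Let $u$ be given by Proposition \ref{psh} on $D$.
The function $u_*=\max_i u\circ z^i$ is negative and continuous on $G$. It is
plurisubharmonic off an analytic set, hence everywhere. By Lemma \ref{hopf},
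\begin{equation}
\label{up1}
\de_G(w)^{\gamma_G}\lesssim-u_*(w)\le-u(z)\lesssim\hd_D(z)^{\al_D}.
\end{equation}
On the other hand, Proposition \ref{list} (iii) gives
$$
|f(x)-w|\le\frac{2|x-z|}{\hd_D(z)},\quad x\in B(z,\de_D(z)).
$$
Let $x$ tend to a point of $\partial D$ closest to $z$. Since $f$ is proper,
$\de_G(f(x))\to0$, and so
\begin{equation}
\label{up2}
\de_G(w)\le\frac{2\de_D(z)}{\hd_D(z)}.
\end{equation}
Eliminating $\hd_D(z)$ between \eqref{up1} and \eqref{up2}, we get
$$
\de_G(w)^{1+\gamma_G/\al_D}\lesssim\de_D(z).
$$

{\it The lower estimate.} Let $v$ be given by Proposition \ref{psh} on $G$.
Lemma \ref{hopf}, applied to $v\circ f$, yields
\begin{equation}
\label{low1}
\de_D(z)^{\gamma_D}\lesssim-v(w)\lesssim\hd_G(w)^{\al_G}.
\end{equation}
For a unit vector $\xi\in\C^n$, set
$$
Q_\xi(y)=\prod_{i=1}^m\langle z^i(y)-z,\xi\rangle,\quad y\in G.
$$
By the Riemann extension theorem $Q_\xi\in\OO(G)$. Moreover $|Q_\xi|\le1$ and
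$Q_\xi(w)=0$. So Proposition \ref{list} (iii) gives
$|Q_\xi(y)|\le2|y-w|/\hd_G(w)$ for $y\in B(w,\de_G(w))$. Take logarithms and
average over $\xi$ in the unit sphere. The mean of $\log|\langle a,\xi\rangle|$
is $\log|a|$ minus a constant depending only on $n$. Therefore
\begin{equation}
\label{low2}
\dist(z,f^{-1}(y))^m\le C_0\frac{|y-w|}{\hd_G(w)},\quad y\in B(w,\de_G(w)),
\end{equation}
with $C_0=C_0(m,n)$. When $y$ tends to a point of $\partial G$ closest to $w$,
all its preimages tend to $\partial D$. Hence
\begin{equation}
\label{low3}
\de_D(z)^m\le C_0\frac{\de_G(w)}{\hd_G(w)}.
\end{equation}
Together with \eqref{low1}, this gives $\de_G(w)\gtrsim\de_D(z)^N$, where
$N=m+\gamma_D/\al_G$.\qed
\smallskip

The same argument gives a little more, and we shall need it in Section
\ref{proof2}.

\begin{corollary}
\label{jac}
In the situation of Proposition \ref{main}, the Jacobian $J=\det f'$ satisfies
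$$
\sup_{B(z,\de_D(z)/8)}|J|\gtrsim\de_D(z)^{nN},\quad z\in D.
$$
\end{corollary}

\noindent{\it Proof.}
Put $r=C_0^{-1}(\de_D(z)/8)^m\,\hd_G(w)$. By \eqref{low3}, $r\le\de_G(w)$. So
\eqref{low2} shows that $B(w,r)\subset f(B(z,\de_D(z)/8))$, and
$$
r^{2n}\lesssim\int_{B(z,\de_D(z)/8)}|J|^2\lesssim\sup_{B(z,\de_D(z)/8)}|J|^2.
$$
Finally, $r\gtrsim\de_D(z)^N$ by \eqref{low1}.\qed
\smallskip

\noindent{\it Proof of Proposition \ref{psh}.}
We glue translates of $-\log\hd_D$, first in space and then across scales. For
pseudoconvex domains this method goes back to Kerzman--Rosay \cite{KR},
Demailly \cite{Dem} and Harrington \cite{Har}. The point here is that it uses
only the values of $\hd_D$ on $D$, and that these behave well under the
translations \eqref{lip}.

Write $d=\hd_D$. By Proposition \ref{list} (i) and (ii), $d$ is continuous,
$\de_D\le d\le1$, and $-\log d$ is plurisubharmonic. Let $z\in D\cap U_j$ and
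$0<s\le s_0$. By \eqref{lip} and Proposition \ref{list} (ii),
$$
\max\{d(z)-s,\ c_0s\}\le d(z+s\nu_j)\le d(z)+s.
$$
Hence $d(z)+s\le(1+2/c_0)\,d(z+s\nu_j)$.

Choose an open set $U_0\Subset D$ such that $U_0,\dots,U_L$ cover $\ov D$, and
put $\nu_0=0$. On $U_0$ the function $d$ is bounded below. It follows that, for
$0\le j\le L$ and $0<s\le s_0$, the continuous plurisubharmonic functions
$$
v_{j,s}(z)=\log\frac{s}{d(z+s\nu_j)},\quad z\in D\cap U_j,
$$
satisfy
\begin{equation}
\label{loc}
0\le v_{j,s}+\log(1+d/s)\le C_1,
\end{equation}
with $C_1$ independent of $j$ and $s$.

Take $\chi_j\in\mathcal C_0^\infty(U_j)$ with $0\le\chi_j\le1$, such that the
sets $\{\chi_j=1\}$ cover $\ov D$. Choose $M>0$ so that all the functions
$(C_1+1)\chi_j+M|z|^2$ are plurisubharmonic, and set
$$
V_s(z)=\max_{j:\,z\in U_j}\bigl(v_{j,s}(z)+(C_1+1)\chi_j(z)+M|z|^2\bigr),
\quad z\in D.
$$
By \eqref{loc}, the maximum is never attained at an index $j$ with
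$\chi_j(z)=0$. So near any point $z_0\in D$, the function $V_s$ is the maximum
of those terms for which $z_0\in\operatorname{supp}\chi_j$. These terms are
defined in a neighborhood of $z_0$. Thus $V_s$ is continuous and
plurisubharmonic on $D$. Put $C_2=2C_1+M+2$ and $W_s=V_s-C_2$. Then
\begin{equation}
\label{glob}
-\log(1+d/s)-C_2\le W_s\le-\log(1+d/s)-1\quad\mbox{on }D.
\end{equation}

Now fix $K\ge2$ with $\log(1+K)\ge2(\log2+C_2)$, and define $\al$ by
$K^\al=2$. Set
$$
s_k=s_0K^{-k},\qquad u_k=s_k^\al W_{s_k},\qquad k\ge0,
$$
and let $D_0=D$ and $D_k=\{z\in D:d(z)<s_{k-1}\}$ for $k\ge1$. Each compact
subset of $D$ meets only finitely many of the open sets $D_k$. Define
$$
u(z)=\max\{u_k(z):z\in D_k\}.
$$
Let $k\ge1$ and $z\in D\cap\partial D_k$. Then $d(z)=s_{k-1}=Ks_k$, so
$z\in D_{k-1}$, and \eqref{glob} gives
$$
u_k(z)\le-s_k^\al\bigl(\log(1+K)+1\bigr)<-2s_k^\al(\log2+C_2)\le u_{k-1}(z).
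$$
So $u_k$ plays no role near $D\cap\partial D_k$. Hence $u$ is continuous and
plurisubharmonic on $D$.

It remains to estimate $u$. We have $u_0\le-s_0^\al\le-s_0^\al d^\al$ on $D$,
and $u_k\le-s_k^\al\le-d^\al/2$ on $D_k$ for $k\ge1$. Thus $-u\gtrsim d^\al$.
For the converse, let $k$ be the largest index with $z\in D_k$. Then
$1\le d(z)/s_k\le\max\{K,1/s_0\}$, and by \eqref{glob}
$$
-u(z)\le-u_k(z)\lesssim s_k^\al\le d(z)^\al.\eqno\qed
$$

\noindent{\it Proof of Lemma \ref{hopf}.}
Let $\mu(z)$ be the infimum of $-u$ on $B(z,\de_D(z)/8)$. It is bounded below
by a positive constant on each compact subset of $D$. Suppose that
$|z-z'|\le\de_D(z)/8$ and $x\in B(z,\de_D(z)/8)$. Then
$$
B(z',\de_D(z')/8)\subset B(x,\de_D(z)/2)\subset D.
$$
The mean value inequality for the positive superharmonic function $-u$ gives
$\mu(z)\ge(7/32)^{2n}\mu(z')$. By \eqref{lip}, a point $z\in D\cap U_j$ can be
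joined to $z+s_0\nu_j$ by $O(1+\log(1/\de_D(z)))$ such steps, and
$\de_D(z+s_0\nu_j)\ge c_0s_0$. The points of $D$ outside
$U_1\cup\dots\cup U_L$ form a compact set. The lemma follows.\qed

\section{Proof of Propositions \ref{proper} and \ref{biho}}
\label{proof2}

\noindent{\it Proof of Proposition \ref{proper}.}
With Proposition \ref{main} at hand, we can follow the scheme of
\cite{Bell81,BC,DF82}. Let $J=\det f'$. We use two results of Bell, neither of
which requires pseudoconvexity.

The first is the transformation formula \cite{Bell82}: if $f:D\to G$ is a
proper holomorphic map between bounded domains in $\C^n$, then
\begin{equation}
\label{bell}
P_D\bigl(J\cdot(\phi\circ f)\bigr)=J\cdot\bigl((P_G\phi)\circ f\bigr),
\quad\phi\in L^2(G).
\end{equation}

The second (cf.~\cite{Bell81}) is that, for a smooth domain $G$, each
holomorphic polynomial $g$ equals $P_G\phi$ for some
$\phi\in\mathcal C^\infty(\ov G)$ vanishing to infinite order on $\partial G$.
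We recall why. Let $\sigma$ be a smooth defining function of $G$. Since
$$
\Delta(\sigma^{k+2}\theta)=(k+2)(k+1)|\nabla\sigma|^2\sigma^k\theta
+O(|\sigma|^{k+1}),
$$
Borel's theorem provides $\theta\in\mathcal C^\infty(\ov G)$ such that
$\phi=g-\Delta(\sigma^2\theta)$ vanishes to infinite order on $\partial G$.
The function $\sigma^2\theta$ lies in $W^{2,2}_0(G)$, so its Laplacian is
orthogonal to all square integrable holomorphic functions.

For such a $\phi$, the Cauchy estimates for $f$ show that any derivative of
order $l$ of $J\cdot(\phi\circ f)$ is
$$
O\bigl(\de_D^{-n-l}\,(\de_G\circ f)^s\bigr)\quad\mbox{for every }s>0.
$$
By Proposition \ref{main}, all these derivatives are bounded, so
$J\cdot(\phi\circ f)\in\mathcal C^\infty(\ov D)$. Condition R and \eqref{bell}
now give
$$
J\cdot(g\circ f)\in\mathcal C^\infty(\ov D)\quad
\mbox{for every holomorphic polynomial }g.
$$
In view of Corollary \ref{jac}, it only remains to apply the next lemma to each
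component of $f$.\qed
\smallskip

The lemma is a form of the division theorem of \cite{BC,DF82}. We include a
short proof.

\begin{lemma}
\label{div}
Let $D\Subset\C^n$ be a smooth domain and $J,h\in\OO(D)$, with $h$ bounded.
Suppose that $Jh^k\in\mathcal C^\infty(\ov D)$ for all $k\ge0$, and that for
some $p>0$
$$
\sup_{B(z,\de_D(z)/8)}|J|\gtrsim\de_D(z)^p,\quad z\in D.
$$
Then $h\in\mathcal C^\infty(\ov D)$.
\end{lemma}

\begin{proof}
Write $\de=\de_D$. We may assume that $|J|\le1$. Given $z\in D$, choose
$z_1\in B(z,\de(z)/8)$ with $|J(z_1)|\gtrsim\de(z)^p$. Then
$B(z,\de(z)/4)\subset B(z_1,\de(z)/2)\subset D$. Since $-\log|J|$ is
non-negative and superharmonic, its mean over $B(z,\de(z)/4)$ is at most
\begin{equation}
\label{mean}
-4^n\log|J(z_1)|\le4^np\log\frac1{\de(z)}+C.
\end{equation}

We show by induction on $j$ that the derivatives of $h$ of order $j$ are
$O(\de^{-\eps})$ for every $\eps>0$. This is clear for $j=0$. Let $j\ge1$, and
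fix $\eps>0$ and an integer $k\ge1$. For $z\in D$ and a unit vector $X$, let
$T(t)$ be the Taylor polynomial of degree $j-1$ of $t\mapsto h(z+tX)$ at
$t=0$. By the induction hypothesis its coefficients are $O(\de(z)^{-\eps})$.
Consider
$$
J(z+tX)\bigl(h(z+tX)-T(t)\bigr)^k
=\sum_{i=0}^k\binom ki(Jh^i)(z+tX)\,(-T(t))^{k-i}.
$$
On the left, the coefficient of $t^{jk}$ is $J(z)(\partial_X^jh(z)/j!)^k$. On
the right it is $O(\de(z)^{-\eps k})$, because every derivative of $Jh^i$ is
bounded. Hence, uniformly in $X$,
$$
\log|\partial_X^jh|\le C+\eps\log\frac1\de-\frac1k\log|J|\quad\mbox{on }D.
$$
Average this over $B(z,\de(z)/4)$. The left hand side is subharmonic, so
\eqref{mean} gives
$$
|\partial_X^jh(z)|\lesssim\de(z)^{-\eps-4^np/k}.
$$
Since $\eps$ and $k$ are arbitrary, polarization in $X$ completes the
induction.

In particular, all derivatives of $h$ are $O(\de^{-1/2})$. Integrating along
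the vectors $\nu_j$ of \eqref{lip}, we see that all of them are bounded. Thus
$h\in\mathcal C^\infty(\ov D)$.
\end{proof}

\noindent{\it Proof of Proposition \ref{biho}.}
Replacing $f$ by $F=f^{-1}$ if necessary, we may assume that $D$ satisfies
Condition R. Then $f$ is smooth on $\ov D$ by Proposition \ref{proper}. We have
to show that $f'$ is invertible on $\partial D$. For pseudoconvex domains this
is a theorem of Forn\ae ss \cite{For}.

Let $\rho$ and $\sigma$ be smooth defining functions of $D$ and $G$. Since
$f(\partial D)\subset\partial G$,
\begin{equation}
\label{defa}
\sigma\circ f=a\rho,\qquad a\in\mathcal C^\infty(\ov D).
\end{equation}
By Lemma \ref{trans} below, $a\ge c>0$ on $\ov D$.

Let $\Lambda(z)$ be the Hilbert--Schmidt norm of $f'(z)^{-1}=F'(f(z))$. The
function $\log\Lambda$ is smooth and plurisubharmonic on $D$. By the Cauchy
estimates and \eqref{defa}, $\Lambda\lesssim|\rho|^{-1}$. We claim that
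\begin{equation}
\label{claim}
\Lambda\lesssim|\rho|^{-3/4}.
\end{equation}

For $\eps>0$ put $\chi_\eps(x)=x^2(x+\eps)^{-5/4}$. For $x>0$ we have
$$
\chi_\eps(x)\le x^{3/4},\qquad0<\frac{\chi_\eps'(x)}{\chi_\eps(x)}\le\frac2x.
$$
Let $t>0$ be a constant to be fixed. The function
$$
\Phi_\eps=\log\Lambda+\log\chi_\eps(-\rho)+t|z|^2
$$
tends to $-\infty$ at $\partial D$, so it attains its maximum at some
$z_\eps\in D$. The computations below are made at $z_\eps$, and their constants
do not depend on $\eps$. We write $\LL$ for the Levi form.

Let $X$ be a vector with $\partial\rho(X)=0$. Then
$$
0\ge\LL\Phi_\eps(X)\ge
-\frac{\chi_\eps'(-\rho)}{\chi_\eps(-\rho)}\LL\rho(X)+t|X|^2,
$$
whence $\LL\rho(X)\ge\frac t2|\rho||X|^2$. By \eqref{defa},
$$
\LL\sigma(f'X)=a\LL\rho(X)+\rho\LL a(X)\ge\Bigl(\frac{ct}2-C\Bigr)|\rho||X|^2,
$$
with $C$ independent of $t$. Fix $t$ so that $ct/2-C\ge1$. Since $\LL\sigma$ is
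bounded, we obtain
\begin{equation}
\label{tang}
|f'X|\gtrsim|\rho|^{1/2}|X|\quad\mbox{if }\partial\rho(X)=0.
\end{equation}

Suppose that $|\rho(z_\eps)|$ is small. Then any vector $Y$ can be written as
$Y=X+Z$ with $\partial\rho(X)=0$ and $|Z|\lesssim|\partial\rho(Y)|$.
Differentiating \eqref{defa} gives
$\partial\sigma(f'Y)=a\,\partial\rho(Y)+\rho\,\partial a(Y)$, and so
$|Z|\lesssim|f'Y|+|\rho||Y|$. Using \eqref{tang} and the boundedness of $f'$,
we find that
$$
|\rho|^{1/2}|Y|\lesssim|f'X|+|Z|\lesssim|f'Y|+|Z|\lesssim|f'Y|+|\rho||Y|.
$$
If $|\rho(z_\eps)|$ is below a fixed threshold, the last term can be absorbed,
and $\Lambda(z_\eps)\lesssim|\rho(z_\eps)|^{-1/2}$. Otherwise $z_\eps$ lies in
a fixed compact subset of $D$, where the same bound is trivial. In both cases
$\Phi_\eps(z_\eps)\le C$. Hence $\Lambda\chi_\eps(-\rho)\lesssim1$ on $D$,
uniformly in $\eps$. Letting $\eps\to0$ proves \eqref{claim}.

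If $f'(b)X=0$ for some $b\in\partial D$ and some unit vector $X$, then
$|f'(z)X|\lesssim|z-b|$. So $\Lambda\gtrsim|\rho|^{-1}$ along the inward normal
at $b$, which contradicts \eqref{claim}. Thus $f'$ is invertible on $\ov D$.

It follows that $F'$ is bounded. Differentiating $F'=(f')^{-1}\circ F$
repeatedly, we see that all derivatives of $F$ are bounded. So $F$ is smooth on
$\ov G$, and by continuity it is the inverse of $f:\ov D\to\ov G$. Finally,
\eqref{bell} shows that $G$ satisfies Condition R.\qed
\smallskip

It remains to prove the transversality used above. We get it from a Hartogs
figure. Analytic discs were used for Hopf lemmas of this kind by
Baouendi--Rothschild \cite{BR} and Chirka--Rea \cite{CR}, and the next lemma
is close to their results.

\begin{lemma}
\label{trans}
Let $f:D\to G$ be a biholomorphic map between smooth bounded domains, and
suppose that $f$ is smooth on $\ov D$. Then the function $a$ in \eqref{defa} is
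positive on $\ov D$.
\end{lemma}

\begin{proof}
Clearly $a>0$ on $D$. Suppose that $a(b)=0$ for some $b\in\partial D$. Put
$q=f(b)$, and let $\nu$ and $\nu'$ be the inward unit normals at $b$ and $q$.
We normalize $\sigma$ so that
$\sigma(q+X)=-\Re\langle X,\nu'\rangle+O(|X|^2)$.

Since $f$ is holomorphic in $D$, the Taylor series of $f(b+\zeta\nu)$ at
$\zeta=0$ contains only powers of $\zeta$. The Taylor series of
$\sigma(f(b+\zeta\nu))$ is not zero, by the lower estimate in Proposition
\ref{main}. Let $H$ be its first non-zero homogeneous part, a real polynomial
in $\zeta,\ov\zeta$ of some degree $l$. As $a(b)=0$, we have $l\ge2$. If
$\Re\zeta>0$, then $b+s\zeta\nu\in D$ for small $s>0$. Hence $H\le0$ on
$\{\Re\zeta\ge0\}$. Let $\Gamma$ be the Taylor polynomial of degree $l$ of
$f(b+\zeta\nu)$. Then
\begin{equation}
\label{taylor}
\sigma(\Gamma(\zeta))=H(\zeta)+O(|\zeta|^{l+1}),\quad\zeta\in\C,\ \zeta\to0.
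\end{equation}

We first find a holomorphic polynomial $\psi$ with $\psi(0)=0$ such that
$H\circ\psi$ has negative mean on $\partial\D$. Let
$\D^+=\{\zeta\in\D:\Re\zeta>0\}$, and consider the Jordan domain
$\Omega_r=\D^+\cup\{|\zeta|<r\}$ for small $r>0$. Since $H\not\equiv0$, there
is an arc $E$ of the open right unit half-circle on which $H\le-c_1<0$.

By the classical Hopf lemma, the harmonic measure of $E$ in $\D^+$ is
$\gtrsim r$ at the points with $|\zeta|=r/2$ and $|\arg\zeta|\le\pi/4$. The
harmonic measure of $E$ in $\Omega_r$ is larger. By the mean value property, it
is therefore $\gtrsim r$ at $0$. On the other hand, $H\le Cr^l$ on all of
$\partial\Omega_r$. So the integral of $H$ against the harmonic measure of
$\Omega_r$ at $0$ is at most $Cr^l-c_2r$, which is negative for small $r$. This
integral is the mean over $\partial\D$ of $H\circ\psi_r$, where
$\psi_r:\D\to\Omega_r$ is a conformal map with $\psi_r(0)=0$. The map $\psi_r$
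is continuous on $\ov\D$, and a close enough polynomial approximation of it
gives $\psi$.

Denote the mean of $H\circ\psi$ by $-2\kappa$, so that $\kappa>0$. There is a
holomorphic polynomial $h$ with
$$
\Re h=H\circ\psi+\kappa\quad\mbox{on }\partial\D,\qquad h(0)=-\kappa.
$$
Fix a small $s_*>0$. For $0<\eps\ll s_*$, consider the discs
$$
A_s(\lambda)=\Gamma(\eps\psi(\lambda))+\bigl(\eps^lh(\lambda)+s\bigr)\nu',
\quad\lambda\in\ov\D,\ 0\le s\le s_*.
$$
By \eqref{taylor}, for $|\lambda|=1$ we have
$$
\sigma(A_0(\lambda))=\eps^l\bigl(H(\psi(\lambda))-\Re h(\lambda)\bigr)
+O(\eps^{l+1})=-\kappa\eps^l+O(\eps^{l+1}).
$$
Fix $\eps$ so small that this is negative and that $A_{s_*}(\ov\D)\subset G$.
Near $q$ the function $\sigma$ decreases in the direction $\nu'$, so the
boundaries of all the discs $A_s$ lie in $G$. Their centers are the points
$q+(s-\kappa\eps^l)\nu'$, which lie in $G$ for $s>\kappa\eps^l$. By Proposition
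\ref{list} (iv), there is $c_3>0$ such that
$$
\hd_G(q+\tau\nu')\ge c_3\quad\mbox{for all small }\tau>0.
$$

So the Taylor series of $F=f^{-1}$ at $q+\tau\nu'$, for $\tau$ small, converges
in a ball containing $q$. Small balls about $q$ meet $G$ in connected sets, so
this series extends $F$ holomorphically to a neighborhood of $q$. Then
$F'(q)f'(b)$ is the identity. Hence $d(\sigma\circ f)(b)\ne0$, that is,
$a(b)\ne0$. This is a contradiction.
\end{proof}

\section{Properties of the function $\hd_D$}
\label{propdist}

Here are the facts about $\hd_D$ that were used above. They follow from the
classical theory of envelopes of holomorphy, and they hold whether or not the
envelope is univalent.

\begin{proposition}\label{list}
Let $D\Subset\C^n$ be a domain.
\smallskip

(i) $\de_D\le\hd_D\le\diam D$, and $-\log\hd_D$ is plurisubharmonic on $D$.
\smallskip

(ii) If the segment $[z,x]$ lies in $D$, then $|\hd_D(z)-\hd_D(x)|\le|z-x|$.
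\smallskip

(iii) If $h\in\OO(D,\C^k)$ and $|h|\le1$, then the Taylor series of $h$ at
$z\in D$ converges in $B(z,\hd_D(z))$, and its sum has norm at most $1$. In
particular,
$$
|h(x)-h(z)|\le\frac{2|x-z|}{\hd_D(z)},\quad x\in B(z,\de_D(z)).
$$

(iv) Let $A:[0,s_*]\times\ov\D\to\C^n$ be continuous, with each
$A_s=A(s,\cdot)$ holomorphic in $\D$. Suppose that $D$ contains
$A_{s_*}(\ov\D)$ and the compact set $K=A([0,s_*]\times\partial\D)$. If
$A_s(0)\in D$ for all $s\in[s',s_*]$, then $\hd_D(A_{s'}(0))\ge\min_K\de_D$.
\end{proposition}

\noindent{\it Proof.}
Let $\pi:\widehat D\to\C^n$ be the envelope of holomorphy of $D$ (see
\cite[Section 5.4]{Hor}). It is a connected Stein Riemann domain containing $D$
as an open subset, $\pi$ is the inclusion on $D$, and every holomorphic
function on $D$ extends to $\widehat D$. Let $d(x)$ be the radius of the
largest univalent ball about $x\in\widehat D$. Then $-\log d$ is
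plurisubharmonic on $\widehat D$, and $\hd_D=d|_D$. We shall also use that a
path in $\C^n$ has at most one lift to $\widehat D$ with a given initial point.
\smallskip

(iii) If $g\in\OO(D)$ omits a value $c$, then $1/(g-c)$ extends to
$\widehat D$, so the extension of $g$ omits $c$ too. Applying this to
$g=\langle h,\xi\rangle$ for all unit vectors $\xi$, we see that the extension
of $h$ has norm at most $1$. Restrict it to the univalent ball about $z$ and
use the Schwarz lemma.
\smallskip

(i) Only the upper bound needs a proof. It follows from (iii), applied to the
map $x\mapsto(x-z)/\diam D$.
\smallskip

(ii) If $|z-x|<\hd_D(z)$, then by uniqueness of lifts the segment $[z,x]$ lies
in the univalent ball about $z$. Hence $\hd_D(x)\ge\hd_D(z)-|z-x|$. This
inequality is trivial when $|z-x|\ge\hd_D(z)$. Now exchange $z$ and $x$.
\smallskip

(iv) Put $c=\min_K\de_D$. Suppose that $A$ has a continuous lift to
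$\widehat D$ on $[s,s_*]\times\ov\D$, equal to $A_{s_*}$ at $s_*$. By
uniqueness of lifts, the boundaries of the lifted discs lie in $K\subset D$.
By the maximum principle for $-\log d$, we then have $d\ge c$ on all these
discs. Since $A$ is uniformly continuous, the lift can be continued below $s$
by an amount that does not depend on $s$. So $A$ lifts on all of
$[0,s_*]\times\ov\D$, with $d\ge c$ on the image. The path $s\mapsto A_s(0)$,
$s'\le s\le s_*$, lies in $D$ and is therefore its own lift. This gives the
claim.\qed

\end{document}
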